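\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\begin{center}
{\Large Measure equivalence rigidity of fundamental groups of\\[1mm]
manifolds with hyperbolic pieces}

\vskip5mm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a compact manifold of dimension at least $3$ obtained by gluing
cusped hyperbolic manifolds along tori, for instance a non-geometric
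$3$-manifold whose JSJ pieces are all hyperbolic.

We determine the countable groups that are measure equivalent to $\pi_1(M)$.
If one piece is non-arithmetic, each of them is virtually isomorphic to
$\pi_1(M)$. This gives superrigid knot groups, and closed aspherical manifolds
with superrigid fundamental group in every dimension $n\geq3$. No
integrability is assumed.

The non-arithmetic piece is needed: we construct two closed $3$-manifolds with
the same arithmetic pieces whose groups are measure equivalent and not
commensurable.
\end{abstract}

\section{Introduction}

Let $\Gamma$ and $\Lambda$ be countable groups. Following Gromov~\cite{Gr},
they are {\em measure equivalent} if they have commuting measure-preserving
actions on a measure space, each with a fundamental domain of finite positive
measure. This holds for two lattices in the same locally compact group. It
also holds for {\em virtually isomorphic} groups, that is, groups which become
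isomorphic after dividing by finite normal subgroups and passing to subgroups
of finite index. A group is {\em superrigid} if it is virtually isomorphic to
every countable group measure equivalent to it. Examples are found among
mapping class groups~\cite{K1}, amalgams of higher rank lattices~\cite{K2},
the groups ${\rm Out}(F_N)$~\cite{GH}, handlebody groups~\cite{HeH} and Higman
groups~\cite{HH}.

We are concerned with the problem of classifying $3$-manifold groups up to
measure equivalence. For quasi-isometry, the non-geometric manifolds were
classified, with some arithmetic exceptions, by Behrstock and
Neumann~\cite{BN}, on the basis of~\cite{KL} and~\cite{Sc}. Their main case is
that of manifolds whose pieces are all hyperbolic and not all arithmetic. To
our knowledge the measure equivalence class had not been determined for any
such manifold.

The closest results are those of Kida~\cite{K2} on amalgams. He recognizes the
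vertex groups by means of property~(T), through~\cite{AS}, and then applies
Zimmer's cocycle superrigidity to them. Hyperbolic lattices have neither
property. For them Bader, Furman and Sauer~\cite{BFS} extended volume rigidity
from representations to cocycles, and deduced a version of Mostow's theorem
for {\em integrable} couplings.

Here we solve the problem for manifolds with only hyperbolic pieces, in every
dimension $n\geq 3$. We call them {\em piecewise hyperbolic}
(Definition~\ref{d ph}). Manifolds with Seifert pieces are not classified. We
now describe the contents of the sections.

Section~\ref{s def} introduces trees of lattices, weights and matching
equations. Informally, a weight gives a multiplicity to each common finite
cover of two pieces, and the equations say that the cusps of these covers can
be paired off.

In Section~\ref{s van} we prove three vanishing results for the cohomology of
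hyperbolic lattices with $\ell^1$ coefficients. In Section~\ref{s str} we
derive from them a substitute for property~(T) (Theorem~\ref{t tree}) and the
integrability required by~\cite{BFS} (Theorem~\ref{t taut}).

Section~\ref{s cl} contains the classification:

\medskip\noindent
{\bf Theorem \ref{t cl}} {\em Let $M$ be piecewise hyperbolic. A countable
group is measure equivalent to $\pi_1(M)$ if and only if its quotient by some
finite normal subgroup has a tree of lattices and a weight that satisfies the
matching equations.}
\medskip

Our main result is proved in Section~\ref{s rig}:

\medskip\noindent
{\bf Theorem \ref{t rig}} {\em If $M$ is piecewise hyperbolic and has a
non-arithmetic piece, then $\pi_1(M)$ is superrigid.}
\medskip

Section~\ref{s ex} shows that the second hypothesis cannot be omitted:

\medskip\noindent
{\bf Theorem \ref{t ex}} {\em There are two closed piecewise hyperbolic
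$3$-manifolds whose fundamental groups are measure equivalent and not
virtually isomorphic.}
\medskip

In Section~\ref{s cor} we give examples, and we deduce orbit equivalence and
W$^*$-superrigidity for the mixing actions of $\pi_1(M)$, whether or not the
pieces are arithmetic.

\section{General definitions}\label{s def}

Throughout, $n\geq3$ and $G=\Isom(\HH^n)$. Measure spaces are standard and
$\sigma$-finite, maps between them are measurable, and null sets are ignored.

\begin{defi}[Piecewise hyperbolic manifold]\label{d ph}
A {\em piece} is obtained by truncating the cusps of a complete, non-compact
hyperbolic $n$-manifold of finite volume whose cusp sections are tori. A
connected manifold is {\em piecewise hyperbolic} if it is obtained from
finitely many pieces by gluing one or more disjoint pairs of boundary tori via
affine diffeomorphisms.
\end{defi}

\begin{defi}[Tree of lattices]
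A {\em tree of lattices} for a group $\Lambda$ consists of:
\begin{itemize}
\item an action of $\Lambda$, possibly with inversions, on a tree with at
least one edge, having finitely many orbits of vertices;
\item a copy $\HH_w$ of $\HH^n$ for each vertex $w$, and a {\em marked point}
$p_f\in\partial\HH_w$ for each oriented edge $f$ with origin $w$;
\item an action of $\Lambda$ on $\bigsqcup_w\HH_w$ by isometries
$\HH_w\to\HH_{\lambda w}$, with $\lambda p_f=p_{\lambda f}$.
\end{itemize}
We require that the stabilizer $\Lambda_w$ act faithfully on $\HH_w$ as a
lattice, and that the marked points be distinct parabolic points of this
lattice.
\end{defi}

We write $\bar f$ for the reverse of $f$. The group
$\Lambda_f=\Lambda_{\bar f}$ is the stabilizer of $p_f$ in $\Lambda_w$, so it
is crystallographic. Its translation subgroup $L_f\cong\Z^{n-1}$ consists of
the elements whose centralizer has finite index. Hence $L_f=L_{\bar f}$.

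From now on $M$ is piecewise hyperbolic and $\Gamma=\pi_1(M)$. The
Bass--Serre tree $T$ of the decomposition is a tree of lattices for $\Gamma$,
without inversions and with $\Gamma_e=L_e$. A non-trivial translation fixes
only one point at infinity, so distinct unoriented edges of $T$ have trivial
common stabilizer. The only finite $\Gamma_v$-orbit of vertices is $\{v\}$.

Let $T'$ be a tree of lattices for $\Lambda$. We use $v,e$ for vertices and
oriented edges of $T$, and $w,f$ for those of $T'$. An isometry
$a:\HH_w\to\HH_v$, with {\em source} $w$ and {\em target} $v$, is {\em marked}
if it maps the set of marked points onto the set of marked points. Marked
points are dense, so some finite set of them is fixed pointwise only by the
identity. Thus there are countably many marked isometries. The group
$\Gamma\times\Lambda$ acts on them by $a\mapsto\gamma a\lambda^{-1}$, and each
factor acts freely.

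\begin{defi}[Geometric isomorphism]
An isomorphism of trees $g:T'\to T$ is {\em geometric} if for each $w$ there
is a (necessarily unique) isometry $g_w:\HH_w\to\HH_{gw}$ such that
$g_wp_f=p_{gf}$ for all $f$ with origin $w$.
\end{defi}

\begin{defi}[Germs]
A {\em germ} is a marked isometry $a:\HH_w\to\HH_v$ such that
$\Gamma_v\cap a\Lambda_wa^{-1}$ has finite index in both groups. An {\em edge
germ} with source $f$ and target $e$ is a linear isomorphism
$A:L_f\otimes\Q\to\Gamma_e\otimes\Q$. The same map with source $\bar f$ and
target $\bar e$ is denoted by $\bar A$. A germ $a$ {\em extends} $A$ if
$ap_f=p_e$ and conjugation by $a$ induces $A$.
\end{defi}

The stabilizer of $A$ in $\Gamma\times\Lambda$ is $\Gamma_e\times L_f$. In
this group all the germs extending $A$ have the same stabilizer, namely
\begin{equation}\label{e D}
D_A=\{(\gamma,\lambda)\in\Gamma_e\times L_f:\ \gamma=A\lambda\}=D_{\bar A}.
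\end{equation}

\begin{defi}[Weights and matching equations]
A {\em weight} is a non-zero $\Gamma\times\Lambda$-invariant function
$a\mapsto x_a\geq0$ on the germs such that, for each $v$, the sum $x(v)$ of
$x_a$ over the $\Lambda$-orbits of germs with target $v$ is finite. Let $x(A)$
be the sum of $x_a$ over the $L_f$-orbits of germs extending $A$. It is at
most $x(v)$, where $v$ is the origin of $e$. The {\em matching equations} are
$$x(A)=x(\bar A)\qquad\text{for all edge germs }A.$$
\end{defi}

Let $x^*(w)$ be the sum of $x_a$ over the $\Gamma$-orbits of germs with source
$w$. Then
\begin{equation}\label{e vol}
\sum_{v\bmod\Gamma}x(v)\,\vol(\HH_v/\Gamma_v)=
\sum_{w\bmod\Lambda}x^*(w)\,\vol(\HH_w/\Lambda_w),
\end{equation}
because the $\Gamma\times\Lambda$-orbit of $a$ contributes to each side $x_a$
times the covolume of $\Gamma_v\cap a\Lambda_wa^{-1}$.

\begin{defi}[Embeddings and couplings]
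Let $\Gamma_1,\Gamma_2$ be countable groups. A {\em measure embedding} of
$\Gamma_1$ in $\Gamma_2$ is a non-zero measure space $(\Omega,m)$ with a
measure-preserving action of $\Gamma_1\times\Gamma_2$, such that each factor
acts freely with a fundamental domain and $m(\Omega/\Gamma_2)<\infty$. It is a
{\em coupling} if also $m(\Omega/\Gamma_1)<\infty$.
\end{defi}

\begin{rem}\label{r std}
We use three standard facts about such an embedding.
\begin{enumerate}
\item If $\Gamma_2$ is finite, or amenable, then so is $\Gamma_1$.
\item Given a $\Gamma_1$-invariant, $\Gamma_2$-equivariant map from $\Omega$
to a countable set, a fibre of positive measure is a measure embedding of
$\Gamma_1$ in the stabilizer of the corresponding point.
\item A $\Gamma_2$-invariant, $\Gamma_1$-equivariant map defined on $\Omega$
pushes the measure of $\Omega/\Gamma_2$ to a finite $\Gamma_1$-invariant
measure.
\end{enumerate}
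\end{rem}

\section{Vanishing of cohomology}\label{s van}

In this section $\Delta<G$ is a torsion-free cocompact lattice, $\Omega$ is a
measure embedding of $\Delta$ in a countable group $\Lambda$, and
$X=\Omega/\Lambda$. For a countable $\Lambda$-set $I$, let $\MM^0(I)$ be the
$\Delta$-module of $\Lambda$-equivariant maps $\Omega\to\ell^1(I)$. Let
$\MM^1(I)$ be the submodule of maps whose norm is integrable on $X$.

\begin{teo}\label{t van}
If $\Lambda$ acts freely on $I$, then
$$\text{\rm(1)}\ \ H^2(\Delta,\MM^1(I))=0,\qquad
\text{\rm(2)}\ \ H^1(\Delta,\MM^0(I))=0.$$
If $\Lambda$ acts on $I$ with amenable stabilizers, then
$$\text{\rm(3)}\ \ H^1(\Delta,\MM^1(I))=0.$$
\end{teo}

We set up the notation for the proof. Let $Z=(\Omega\times I)/\Lambda$, with
projection $\pi:Z\to X$. Then $\MM^1(I)=L^1(Z)$, and $\MM^0(I)$ consists of
the functions on $Z$ that are summable on almost every fibre of $\pi$. If $I$
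is free, then $Z$ is a union of copies of $\Omega$, so $\Delta$ acts freely on
$Z$ with a fundamental domain. We write a homogeneous $k$-cochain as a family
of functions $c_z$ on $\Delta^{k+1}$, $z\in Z$, with
$c_{\delta z}(\delta\delta_0,\dots,\delta\delta_k)=c_z(\delta_0,\dots,\delta_k)$.

Fix $o\in\HH^n$ and a smooth, compactly supported, equivariant partition of
unity $(\chi_\delta)_{\delta\in\Delta}$ on $\HH^n$, with $\chi_1=1$ on a small
ball $B$ around $o$.

For (1) and (3) we integrate along a flow, as is done in $L^p$-cohomology
(see~\cite{Gr},~\cite{Pa}). Given a point of $\partial\HH^n$, place it at
$\infty$ in the half-space model and let $\phi_t(y,h)=(y,e^{-t}h)$. For
$t\geq0$ this map multiplies volumes by $e^{(n-1)t}$ and lengths by at most
$e^t$. So for every $k$-form $\theta$ and every measurable set $K$
\begin{equation}\label{e flow}
\int_K|\phi_t^*\theta|\leq e^{(k-n+1)t}\int_{\phi_tK}|\theta|.
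\end{equation}
Let $\iota$ be the contraction with the unit vector field that generates the
flow, and set
$$P_s\theta=-\int_0^s\phi_t^*(\iota\theta)\,dt,\qquad P=P_\infty.$$
For $k=1,2$ and $\theta\in L^1$, inequality~(\ref{e flow}) applied to
$\iota\theta$ shows that $P_s\theta\to P\theta$ in $L^1$ and that
$\|P\theta\|_1\leq\|\theta\|_1$. If $\theta$ is smooth and closed, Cartan's
formula gives
\begin{equation}\label{e cartan}
dP_s\theta=\theta-\phi_s^*\theta.
\end{equation}

\begin{proof}[Proof of {\rm(1)}]
For a function $c$ on $\Delta^{k+1}$, let $\|c\|_R$ be the sum of $|c|$ over
the tuples such that $\{\delta_0o,\dots,\delta_ko\}$ has diameter at most $R$.
A cochain has values in $L^1(Z)$ if and only if, for each $R$, the function
$\|c_z\|_R$ is integrable on a fundamental domain for $\Delta$ in $Z$.

It is therefore enough to associate linearly to each function $c$ on
$\Delta^3$, with $dc=0$ and all $\|c\|_R$ finite, a function $\beta$ on
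$\Delta^2$ with $d\beta=c$ and $\|\beta\|_R\leq C\|c\|_{R'}$, where $C$ and
$R'$ depend only on $R$. One then applies this on a fundamental domain and
extends by equivariance.

Let $q=c(1,\cdot,\cdot)$, so that $dq=c$. For $a\in\Delta$ set
$$\alpha=\sum_{\gamma,\delta}q(\gamma,\delta)\chi_\gamma\,d\chi_\delta,\qquad
U_a=\sum_\delta q(a,\delta)\chi_\delta,$$
$$\alpha_a=\alpha-dU_a=\sum_{\gamma,\delta}c(a,\gamma,\delta)\chi_\gamma\,
d\chi_\delta.$$
On a ball of fixed radius around $ao$, the forms $\alpha_a$ and
$\theta=d\alpha=d\alpha_a$ are bounded by a constant times
$\sum|c(a,\gamma,\delta)|$, the sum being over $\gamma,\delta$ at bounded
distance from $a$. Hence $\|\theta\|_1\leq C\|c\|_{R'}$ for suitable
constants. By~(\ref{e flow}), $\phi_s^*\theta\to0$ in $L^1(K)$ for every
compact $K$, because $n\geq3$ and $\phi_sK$ leaves every compact set.
By~(\ref{e cartan}), $dP\theta=\theta$ as distributions. So
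$\alpha-P\theta=dU$ with $U\in W^{1,1}_{\rm loc}$.

Let $u(a)$ be the mean of $U$ on $aB$ and let $\beta=q-du$. Then $d\beta=c$.
The mean of $U-U_a$ on $bB$ is $u(b)-q(a,b)$, and $q(a,a)=c(a,a,a)$. If
$d(ao,bo)\leq R$, the Poincar\'e inequality for $U-U_a$ gives
$$|\beta(a,b)-c(a,a,a)|\leq C\int_{B(ao,r)}\big(|\alpha_a|+|P\theta|\big),$$
with $C,r$ depending only on $R$. The balls $B(ao,r)$ have bounded overlap, so
summing over $a,b$ gives the required estimate.
\end{proof}

\begin{proof}[Proof of {\rm(3)}]
The $\Delta$-equivariant maps $\Omega\to{\rm Prob}(\partial\HH^n)$ form a
non-empty, weak-$*$ compact convex set. Each stabilizer $\Lambda_i$ has a
fixed point in it. Since $Z$ is a union of spaces $\Omega/\Lambda_i$, we get
an equivariant map $z\mapsto\nu_z$ from $Z$ to ${\rm Prob}(\partial\HH^n)$.
The measure $\int\delta_z\otimes\nu_z\,dz$ on $Z'=Z\times\partial\HH^n$ is
invariant, and $L^1(Z)$ is an equivariant retract of $L^1(Z')$. After
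replacing $Z$ by $Z'$, we have an equivariant map $Z\to\partial\HH^n$.

This map defines a flow $\phi_t$ on $Z\times\HH^n$ that commutes with
$\Delta$. Thus~(\ref{e flow}) and its consequences hold for invariant families
of forms $(\theta_z)$, with integrals taken over $(Z\times\HH^n)/\Delta$.

Let $c$ be a $1$-cocycle in $L^1(Z)$, and let
$U_z=\sum_\delta c_z(1,\delta)\chi_\delta$. Then
$U_{\gamma z}\circ\gamma=U_z+c_z(\gamma^{-1},1)$, so $\theta_z=dU_z$ is an
invariant integrable family. We have
$\|\phi_s^*\theta\|_1\leq e^{(2-n)s}\|\theta\|_1\to0$. Hence $W=P\theta$ is an
invariant integrable function with $dW_z=dU_z$, and $U_z-W_z$ is a constant
$k(z)$. Since $U_z=0$ on $B$, we have $k\in L^1(Z)$. Finally
$c_z(\gamma^{-1},1)=k(\gamma z)-k(z)$, so $c$ is a coboundary.
\end{proof}

For (2) we prune a percolation, in the spirit of~\cite{BLS}, and use von
Neumann dimension as in~\cite{Ga}.

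\begin{proof}[Proof of {\rm(2)}]
Choose a finite generating set $S$ of $\Delta$ containing a basis
$s_1,s_2,s_3$ of a free subgroup. Make $Z$ a graph with edge set
$E=Z\times S$, where $(z,s)$ goes from $z$ to $sz$. Each orbit is a copy of
the Cayley graph. A cocycle is a function $b$ on $E$, with sum zero along each
finite cycle, such that
$$N(x)=\sum_{\pi(z)=x}\ \sum_{e\ni z}|b(e)|$$
is finite for almost all $x$. We look for $\xi\in\MM^0(I)$ with $d\xi=b$.

\smallskip\noindent{\em Step 1: large sets that expand.}
Fix $k$. At time $0$ remove from $X$ the set $\{N>k\}$. At each later time
remove the points $x$ such that $sx$ has already been removed for at least
four of the six elements $s=s_i^{\pm1}$. Let $X_k$ be the set of points that
are never removed. These sets increase with $k$.

Let $r=m(X\setminus X_k)$. Consider the pairs $(x,s)$ such that $x$ is removed
and $sx$ is removed strictly earlier. The involution
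$(x,s)\mapsto(sx,s^{-1})$ shows that they have measure at most $6r/2$.
Therefore $4(r-m\{N>k\})\leq3r$, that is, $r\leq4m\{N>k\}$. So the $X_k$
exhaust $X$.

Let $Z_k=\pi^{-1}(X_k)$, let $E_k$ be the set of edges with both ends in
$Z_k$, and let $d_k$ be the coboundary of this subgraph. The subgraph has a
spanning forest with all degrees at least $3$. A set $F\subset Z_k$ of finite
measure meets almost every orbit in a finite set, so its edge boundary in
$E_k$ has measure at least $m(F)$. Integrating over level sets we get
\begin{equation}\label{e iso}
\|h\|_1\leq\|d_kh\|_1\qquad\text{if }m\{|h|>t\}<\infty\text{ for all }t>0.
\end{equation}
For $h\in L^2(Z_k)$ we apply this to $h^2$ and obtain
$\|h\|_2\leq C\|d_kh\|_2$. Thus $d_k:L^2(Z_k)\to L^2(E_k)$ is injective and
has closed range.

\smallskip\noindent{\em Step 2: the restriction of $b$ to $E_k$ is in the
range of $d_k$.}
This restriction is bounded and integrable, so it is in $L^2$. We must show
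that on almost every orbit it is orthogonal to the $\ell^2$-cycles supported
in $E_k$.

The map $\delta\mapsto\delta z$ pulls $E_k$ back to a set of edges of the
Cayley graph that depends only on $x=\pi(z)$. Let $\mathcal Z$ be the space of
$\ell^2$-cycles of the Cayley graph. Let $\mathcal Z_k(x)$ be the subspace of
those supported in this set, and let $\mathcal B_k(x)$ be the closed span of
the finite cycles in $\mathcal Z_k(x)$. The first $\ell^2$-Betti number of
$\Delta$ is zero, as $n\geq3$ (see~\cite[Theorem 1.62]{Lu}). This means that
finite cycles are dense in $\mathcal Z$. Hence $\bigcup_l\mathcal B_l(x)$ is
dense in $\mathcal Z$.

These equivariant fields of subspaces have finite von Neumann dimension over
$L^\infty(X)\rtimes\Delta$, and
$$\dim(\mathcal Z_k\cap\mathcal B_l)\geq
\dim\mathcal Z_k+\dim\mathcal B_l-\dim\mathcal Z
\longrightarrow\dim\mathcal Z_k\qquad(l\to\infty).$$
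So $\bigcup_l(\mathcal Z_k(x)\cap\mathcal B_l(x))$ is dense in
$\mathcal Z_k(x)$ for almost all $x$. Let $l\geq k$ and
$\theta\in\mathcal Z_k(x)\cap\mathcal B_l(x)$. Then
$\langle b|_{E_k},\theta\rangle=\langle b|_{E_l},\theta\rangle=0$, because
$b|_{E_l}$ is square-summable on the orbit and vanishes on the finite cycles
of $E_l$.

\smallskip\noindent{\em Step 3.}
We have found $\xi_k\in L^2(Z_k)$ with $d_k\xi_k=b|_{E_k}$. Since $d_k$ is
injective, the $\xi_k$ are the restrictions of a single function $\xi$, and
$d\xi=b$. By~(\ref{e iso}) each $\xi_k$ is integrable, so $\xi$ is summable on
almost every fibre of $\pi$.
\end{proof}

\section{Straightening of cocycles}\label{s str}

We apply Theorem~\ref{t van} through the following lemma.

\begin{lemma}\label{l qc}
Let $\Delta,\Lambda,\Omega$ be as in Section~\ref{s van}. Let $V$ and $I$ be
countable $\Lambda$-sets, with $I$ free. Let $\psi:\Omega\to V$ and
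$q:V^2\to\ell^1(I)$ be $\Lambda$-equivariant, and suppose that
$\|q(y,y')+q(y',y'')-q(y,y'')\|$ is bounded. Then there is $\xi\in\MM^0(I)$
such that, for all $\delta\in\Delta$, the map
$$\omega\mapsto q(\psi(\omega),\psi(\delta\omega))+\xi(\omega)-\xi(\delta\omega)$$
belongs to $\MM^1(I)$.
\end{lemma}

\begin{proof}
The formula
$Q(\gamma,\delta)(\omega)=q(\psi(\gamma^{-1}\omega),\psi(\delta^{-1}\omega))$
defines a cochain in $\MM^0(I)$. Its coboundary is bounded, so it has values
in $\MM^1(I)$. By Theorem~\ref{t van}(1), $dQ=d\beta$ for a cochain $\beta$ in
$\MM^1(I)$. By Theorem~\ref{t van}(2), $Q-\beta$ is the coboundary of some
$\xi\in\MM^0(I)$.
\end{proof}

An equivariant map $\psi$ always exists, since $\Lambda$ has a fundamental
domain.

\begin{teo}\label{t tree}
Let $\Lambda$ act without inversions on a countable tree with vertex set $V$.
Suppose that edge stabilizers are amenable and that distinct unoriented edges
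have trivial common stabilizer. If $\Omega$ is a measure embedding of a
lattice $\Gamma_0<G$ in $\Lambda$, then there is a $\Gamma_0$-invariant,
$\Lambda$-equivariant map $\Omega\to V$.
\end{teo}

\begin{proof}
Let $E$ be the set of edges, oriented in an invariant way. A non-zero
$\mu\in\ell^1(V)$ determines a vertex equivariantly: take the circumcenter of
the finite set where $|\mu|$ is maximal, and if this is the midpoint of an
edge take the origin of that edge. So it suffices to find a map to
$\ell^1(V)\setminus\{0\}$.

Suppose first that $\Gamma_0=\Delta$ is torsion-free and cocompact. The set
$I$ of ordered pairs of distinct adjacent edges is a free $\Lambda$-set. Write
the geodesic from $y$ to $y'$ as a chain
$[y,y']=\sum_{i=1}^l\epsilon_ie_i\in\ell^1(E)$, with $\epsilon_i=\pm1$, and
set (compare~\cite{MS})
$$q(y,y')=\frac12\sum_{i<l}
\big(\epsilon_i\,(e_i,e_{i+1})+\epsilon_{i+1}\,(e_{i+1},e_i)\big)\in\ell^1(I).$$
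Around a tripod all terms cancel except those at the center, so the defect of
$q$ is at most $3$. The map $\ell^1(I)\to\ell^1(E)$ induced by
$(e,e')\mapsto e$ sends $q(y,y')$ to within distance $1$ of $[y,y']$.

By Lemma~\ref{l qc}, the cocycle $[\psi(\omega),\psi(\delta\omega)]$ is
cohomologous in $\MM^0(E)$ to a cocycle in $\MM^1(E)$. By
Theorem~\ref{t van}(3) it equals $\eta(\delta\omega)-\eta(\omega)$ for some
$\eta\in\MM^0(E)$. Then $\mu(\omega)=1_{\psi(\omega)}-\partial\eta(\omega)$ is
$\Delta$-invariant and $\Lambda$-equivariant. It is non-zero because its sum
is $1$.

For general $\Gamma_0$, choose any torsion-free cocompact lattice $\Delta$.
The space $(G\times\Omega)/\Gamma_0$ is a measure embedding of $\Delta$ in
$\Lambda$. The first case gives a $\Gamma_0$-invariant, $\Lambda$-equivariant
map $F:(\Delta\backslash G)\times\Omega\to V$. Let $\mu(\omega)$ be the image
of the Haar measure under $F(\cdot,\omega)$.
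\end{proof}

A coupling of two finitely generated groups is {\em integrable} if each group
has a fundamental domain for which the associated cocycle has integrable word
length. We use the following two results of~\cite[Section 1.3]{BFS}, in which
$\Delta<G$ is a cocompact lattice and $G\times G$ acts on $G$ by left and
right multiplication.
\begin{itemize}
\item Each integrable self-coupling of $\Delta$ has a unique equivariant map
to $G$.
\item If all self-couplings of $\Delta$ have a unique equivariant map to $G$,
then so do all self-couplings of the locally compact group $G$.
\end{itemize}

\begin{teo}\label{t taut}
Every coupling $\Omega$ of two lattices $\Gamma_1,\Gamma_2<G$ has a
$\Gamma_1\times\Gamma_2$-equivariant map to $G$.
\end{teo}

\begin{proof}
It suffices to show that all self-couplings of a torsion-free cocompact
lattice $\Delta$ are integrable. Indeed, the self-coupling
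$(G\times\Omega\times G)/(\Gamma_1\times\Gamma_2)$ of $G$ then has an
equivariant map to $G$. Such a map has the form $g_1a(\omega)g_2^{-1}$, and
$a$ is the map we want.

So let $\Omega$ be a coupling of $\Delta$ with a second copy $\Lambda$ of
$\Delta$. Let $V=\Lambda$ and $I$ be the vertices and the edges of a Cayley
graph. By~\cite[Theorem 10]{Mi} there are $1$-chains $q(y,y')$ with boundary
$y'-y$ that satisfy the hypotheses of Lemma~\ref{l qc}. The norm of $q(y,y')$
is at least the word distance, so $d(yo,y'o)\leq\kappa\|q(y,y')\|$ for some
constant $\kappa$. Take $\psi,\xi$ as in the lemma, and for $\zeta\in\HH^n$
set
$$g_\omega(\zeta)=\sup_{y\in V}
\Big(d(\zeta,yo)-\kappa\,\|q(\psi(\omega),y)+\xi(\omega)\|\Big).$$
(Transforms of this kind are used to construct injective hulls,
see~\cite{La}.) This is at most
$d(\zeta,\psi(\omega)o)+\kappa\|\xi(\omega)\|$. So $g_\omega$ is finite,
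convex and proper, and it depends $\Lambda$-equivariantly on $\omega$. By the
lemma and the bound on the defect, $\|g_\omega-g_{\delta\omega}\|_\infty$ is
integrable on $\Omega/\Lambda$.

We claim that if $\zeta_0$ minimizes $g=g_\omega$, then
\begin{equation}\label{e min}
g(\zeta)\geq g(\zeta_0)+d(\zeta,\zeta_0)-6\qquad\text{for all }\zeta.
\end{equation}
Let $\zeta_t$ be a unit speed ray from $\zeta_0$. Choose a term $h$ of the
supremum with $h(\zeta_3)\geq g(\zeta_3)-1$. By the hyperbolic Pythagorean
theorem there are $c,t_0$ such that
$$c+|t-t_0|-\log4\leq h(\zeta_t)\leq c+|t-t_0|.$$
Since $h(\zeta_3)\geq g(\zeta_0)-1\geq h(\zeta_0)-1$ and $3>1+\log4$, we have
$t_0<3$. For $t\geq3$ it follows that
$g(\zeta_t)\geq h(\zeta_3)+t-3-\log4$, which gives~(\ref{e min}). For
$t\leq3$ there is nothing to prove.

Let $\zeta(\omega)$ be the circumcenter of the compact convex set where
$g_\omega$ is minimal. Adding the inequalities~(\ref{e min}) for $g_\omega$
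and $g_{\delta\omega}$ we get
$$d(\zeta(\omega),\zeta(\delta\omega))\leq
\|g_\omega-g_{\delta\omega}\|_\infty+6.$$
Thus the preimage under $\zeta$ of a bounded fundamental domain of $\Lambda$
in $\HH^n$ is a fundamental domain with integrable cocycle. The same argument
applies with the two factors exchanged.
\end{proof}

\section{Weights of couplings}\label{s cl}

We return to $\Gamma=\pi_1(M)$ and prove the classification.

\begin{teo}\label{t cl}
Let $M$ be piecewise hyperbolic. A countable group is measure equivalent to
$\pi_1(M)$ if and only if its quotient by some finite normal subgroup has a
tree of lattices and a weight that satisfies the matching equations.
\end{teo}

The two implications are Propositions~\ref{p weight} and~\ref{p glue}. We
begin with couplings of two manifolds. Once Theorem~\ref{t tree} is available,
the recognition of the tree follows the scheme of~\cite{K2}.

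\begin{prop}\label{p geo}
Let $\Lambda$ be the fundamental group of a piecewise hyperbolic $n$-manifold,
with tree $T'$. Every coupling $\Omega$ of $\Gamma$ and $\Lambda$ has an
equivariant map $\Phi$ to the set of geometric isomorphisms $T'\to T$.
\end{prop}

\begin{proof}
We use Remark~\ref{r std} throughout. For each $v$, Theorem~\ref{t tree} gives
a $\Gamma_v$-invariant, $\Lambda$-equivariant map $\psi_v$ from $\Omega$ to
the vertices of $T'$. It is unique, since two different ones would give a
measure embedding of $\Gamma_v$ in an abelian group. Hence
$\psi_{\gamma v}(\gamma\omega)=\psi_v(\omega)$. In the same way we get maps
$\psi'_w$ to the vertices of $T$.

On $\Omega_{v,w}=\{\psi_v=w\}$ the map $\psi'_w$ is $\Lambda_w$-invariant and
$\Gamma_v$-equivariant. It yields a finite $\Gamma_v$-invariant measure on the
vertices of $T$, so it is equal to $v$. By symmetry,
$\Phi(\omega):w\mapsto\psi'_w(\omega)$ is a bijection with inverse
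$v\mapsto\psi_v(\omega)$.

Let $v,v'$ be joined by an edge $e$, and suppose that
$\Omega_{v,w}\cap\Omega_{v',w'}$ has positive measure. This set is a measure
embedding of $\Gamma_e$ in $\Lambda_w\cap\Lambda_{w'}$. The latter group is
then infinite, so the distinct vertices $w,w'$ are adjacent. By symmetry
$\Phi(\omega)$ is an isomorphism of trees.

If it is not null, $\Omega_{v,w}$ is a coupling of $\Gamma_v$ and $\Lambda_w$.
Theorem~\ref{t taut} gives isometries $a(\omega):\HH_w\to\HH_v$, depending
equivariantly on $\omega\in\Omega_{v,w}$. Let $e,f$ have origins $v,w$. If it
is not null, the set $\{\Phi(\omega)f=e\}$ is a coupling of $\Gamma_e$ and
$\Lambda_f$. On it the map $\omega\mapsto a(\omega)p_f$ is
$\Lambda_f$-invariant and $\Gamma_e$-equivariant. Every finite
$\Gamma_e$-invariant measure on $\partial\HH_v$ is concentrated at $p_e$. Thus
$a(\omega)p_f=p_e$, and $\Phi(\omega)$ is geometric.
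\end{proof}

Let $\GG$ be the group of geometric automorphisms of $T$. It is a Borel
subgroup of ${\rm Aut}(T)$, it contains $\Gamma$, and it acts on
$\bigsqcup_v\HH_v$.

\begin{prop}\label{p weight}
Let $\Sigma$ be a coupling of $\Gamma$ with a countable group $\Lambda$. Then
there are a homomorphism $\rho:\Lambda\to\GG$ with finite kernel and a map
$\Psi:\Sigma\to\GG$ with
$\Psi((\gamma,\lambda)\omega)=\gamma\Psi(\omega)\rho(\lambda)^{-1}$. Moreover
$T$ is a tree of lattices for $\rho(\Lambda)$, and the measures of the sets
$$\Sigma_a=\{\omega:\ \Psi(\omega)_w=a\},\qquad a:\HH_w\to\HH_v,$$
form a weight that satisfies the matching equations.
\end{prop}

\begin{proof}
By Furman's representation theorem~\cite{Fu1}, in the form
of~\cite[Theorem 3.5]{K2}, $\rho$ and $\Psi$ exist under two conditions. First,
every self-coupling of $\Gamma$ must have an equivariant map to the standard
Borel group $\GG$. This is Proposition~\ref{p geo}. Second, the Dirac mass at
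$1$ must be the only probability measure on $\GG$ invariant under conjugation
by $\Gamma$. The map $g\mapsto gv$ sends such a measure to a
$\Gamma_v$-invariant one, so almost every $g$ fixes every $v$, as required.

\smallskip\noindent{\em Step 1: vertex groups.}
Since $\Gamma$ acts freely on marked isometries, each $\Sigma_a$ injects into
$\Sigma/\Gamma$ and has finite measure. Fix $w$. The sets $\Sigma_a$, for $a$
with source $w$, form a countable partition of $\Sigma$. Let
$a:\HH_w\to\HH_v$ satisfy $m(\Sigma_a)>0$. Let $K_w$ and $\bar\Lambda_w$ be
the kernel and the image of $\Lambda_w\to\Isom(\HH_w)$. The group $K_w$
preserves $\Sigma_a$, so it is finite.

The images in $\Sigma/\Lambda$ of the sets $\Sigma_{\gamma a}$,
$\gamma\in\Gamma_v$, all have the same positive measure. They are disjoint for
distinct cosets $\gamma a\bar\Lambda_w$. So
$\Gamma_v\cap a\bar\Lambda_wa^{-1}$ has finite index in $\Gamma_v$. Working in
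$\Sigma/\Gamma$ we see that it has finite index in $a\bar\Lambda_wa^{-1}$ too.
Thus $\bar\Lambda_w$ is a lattice, the marked points are parabolic for it, and
$a$ is a germ.

\smallskip\noindent{\em Step 2: the kernel.}
Let $f$ go from $w$ to $w'$. Then $K_w$ is a finite normal subgroup of
$\Lambda_f$. The image of $\Lambda_f$ in $\bar\Lambda_{w'}$ is
crystallographic, so it has no non-trivial finite normal subgroup. Hence
$K_w\subset K_{w'}$. It follows that all the $K_w$ are equal to $\ker\rho$.

We divide $\Lambda$ and $\Sigma$ by this finite group, which only rescales the
numbers $x_a=m(\Sigma_a)$. Now $x(v)=m(\Sigma/\Lambda)$ and
$x^*(w)=m(\Sigma/\Gamma)$ for all $v,w$. By the Kazhdan--Margulis theorem, the
covolumes of lattices in $G$ are bounded away from zero. So~(\ref{e vol})
shows that $\Lambda$ has finitely many orbits of vertices. We have a tree of
lattices and a weight.

\smallskip\noindent{\em Step 3: the equations.}
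Let $a,a'$ have sources $w,w'$, with $m(\Sigma_a\cap\Sigma_{a'})>0$. Let
$A,A'$ be the edge germs with sources $f,\bar f$ that they extend. The group
$D_A$ preserves $\Sigma_a$, which has finite measure. As $a''$ runs over the
orbit $D_Aa'$, the sets $\Sigma_a\cap\Sigma_{a''}$ are disjoint and have the
same positive measure. So a subgroup of finite index of $D_A$ fixes $a'$, and
$A'=\bar A$ by~(\ref{e D}).

Therefore, if $\Sigma_A$ denotes the union of the $\Sigma_a$ over the germs
extending $A$, we have $\Sigma_A=\Sigma_{\bar A}$. Finally
$x(A)=m(\Sigma_A/L_f)=x(\bar A)$.
\end{proof}

For the converse we glue. The use of an invariant measure to solve gluing
equations goes back to the proofs of Leighton's theorem in~\cite{BK}
and~\cite{Wo}.

\begin{prop}\label{p glue}
Suppose that $\Lambda$ has a tree of lattices $T'$ and a weight $x$ that
satisfies the matching equations. Then $\Gamma$ and $\Lambda$ are measure
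equivalent. If $x$ has integer values, they have isomorphic subgroups of
finite index.
\end{prop}

\begin{proof}
Let $J_a=[0,x_a)$ with Lebesgue measure. In the integer case take instead
$J_a=\{1,\dots,x_a\}$ with counting measure. The group $\Gamma\times\Lambda$
acts on $S=\bigsqcup_a\{a\}\times J_a$ through the first coordinate. Let
$S_v$ be the part with target $v$, and $S^w$ the part with source $w$.

Let $e$ go from $v$ to $v'$. Each germ with target $v$ extends exactly one
edge germ with target $e$. By~(\ref{e D}), the part of $S_v$ over $A$ is, as a
$\Gamma_e\times L_f$-space, the product of $(\Gamma_e\times L_f)/D_A$ with an
interval or a finite set. The measure of the second factor is
$x(A)/[\Gamma_e:\Gamma_e\cap AL_f]$. By the matching equations, the part of
$S_{v'}$ over $\bar A$ is isomorphic to it.

Choosing one isomorphism for each $\Lambda$-orbit of edge germs, we obtain a
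measure-preserving $\Gamma_e\times\Lambda$-equivariant bijection
$\tau_e:S_v\to S_{v'}$ that sends points over $A$ to points over $\bar A$.
Since $\Gamma$ acts without inversions, we can arrange that
$\tau_{\gamma e}=\gamma\tau_e\gamma^{-1}$ and $\tau_{\bar e}=\tau_e^{-1}$. Let
$$\Omega=\Big\{s\in\prod_vS_v:\ \tau_e(s_v)=s_{v'}
\text{ for each edge $e$ from $v$ to $v'$}\Big\}.$$
As $T$ is a tree, each projection $\Omega\to S_v$ is a bijection. They all
induce the same measure on $\Omega$, and it is
$\Gamma\times\Lambda$-invariant. The group $\Lambda$ acts freely, with a
fundamental domain of measure $x(v)$.

For $s\in\Omega$ let $h_s(v)$ be the source of $s_v$. By the choice of the
$\tau_e$, the map $h_s:T\to T'$ sends the edges at $v$ bijectively to the
edges at $h_s(v)$. So it is an isomorphism. For fixed $w$, the map
$s\mapsto s_{h_s^{-1}(w)}$ is then a measure-preserving $\Gamma$-equivariant
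bijection $\Omega\to S^w$. Thus $\Gamma$ acts freely, with a fundamental
domain of measure $x^*(w)$. This is finite by~(\ref{e vol}), so $\Omega$ is a
coupling.

In the integer case both groups have finitely many orbits in $\Omega$. The
stabilizer of a point in $\Gamma\times\Lambda$ then projects isomorphically
onto a subgroup of finite index of each factor.
\end{proof}

\section{Rigidity}\label{s rig}

The goal of this section is the main theorem.

\begin{teo}\label{t rig}
If $M$ is piecewise hyperbolic and has a non-arithmetic piece, then $\pi_1(M)$
is superrigid.
\end{teo}

It rests on a finiteness statement. That non-arithmetic behavior spreads to
the neighboring pieces was observed for quasi-isometries in~\cite{BN}.

\begin{lemma}\label{l fin}
If $M$ has a non-arithmetic piece, then the support of any weight satisfying
the matching equations consists of finitely many
$\Gamma\times\Lambda$-orbits.
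\end{lemma}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{t rig}]
Let $\Lambda$ be measure equivalent to $\Gamma$. After dividing by a finite
normal subgroup, Proposition~\ref{p weight} gives a weight that satisfies the
matching equations. Consider the weights with the same support. By
Lemma~\ref{l fin} they are the positive vectors of a finite-dimensional space.
On this space the matching equations are linear and homogeneous, with integer
coefficients. They have a positive real solution, hence a positive rational
one, hence a positive integer one. Now apply Proposition~\ref{p glue}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l fin}]
Let $\mathcal A_v$ be the set of germs in the support with target $v$. Call
$v$ {\em good} if $\mathcal A_v/\Lambda$ is finite. We show that all vertices
are good.

Two germs with the same source and with target $v$ differ by an element of the
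commensurator of $\Gamma_v$. If $\Gamma_v$ is non-arithmetic, it has finite
index in its commensurator~\cite[Chapter IX]{Ma}. There are finitely many
sources modulo $\Lambda$, so such a $v$ is good.

Now let $e$ go from $v$ to a good vertex $v'$. If an element of $\mathcal A_v$
extends an edge germ $A$ with target $e$, then $x(\bar A)=x(A)>0$. So $\bar A$
is extended by an element of $\mathcal A_{v'}$. Hence these $A$ lie in
finitely many $\Lambda$-orbits. In particular $|\det A|$, computed with
respect to $L_f$ and $\Gamma_e$, takes finitely many values. By invariance the
same holds for the edges in $\Gamma_ve$.

For an oriented edge $f$ of either tree, let $O_f$ be the horosphere at $p_f$
on which $L_f$ has covolume $1$. If $a$ extends $A$, then $aO_f$ and $O_e$ are
concentric at distance $\big|\log|\det A|\big|/(n-1)$.

The orbit $\Gamma_vp_e$ is dense, so we can choose
$e_1,\dots,e_k\in\Gamma_ve$ such that only the identity fixes all the
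$p_{e_i}$. Fix $\zeta\in\HH_v$. A germ $a\in\mathcal A_v$ is determined by the
edges $f_1,\dots,f_k$ with $ap_{f_i}=p_{e_i}$. By the above there is $R$,
independent of $a$, such that $a^{-1}\zeta$ is within distance $R$ of each
$O_{f_i}$.

Modulo $\Lambda$ there are finitely many choices for $f_1$. Modulo $L_{f_1}$,
the point $a^{-1}\zeta$ then lies in a fixed compact set. The horospheres
$O_f$ in a given $\HH_w$ form a locally finite family, so there remain
finitely many choices for $f_2,\dots,f_k$. Thus $v$ is good, and the lemma
follows because $T$ is connected.
\end{proof}

\section{An arithmetic example}\label{s ex}

When all the pieces are arithmetic, a weight can be spread over infinitely
many common covers. We show that this produces new equivalences.

\begin{teo}\label{t ex}
There are two closed piecewise hyperbolic $3$-manifolds whose fundamental
groups are measure equivalent and not virtually isomorphic.
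\end{teo}

\begin{proof}
Let $\OO=\Z[i]$, $F=\Q(i)$, $\varpi=2+i$ and $\Lambda_0=\PGL_2(\OO)$. The
lattice $\Lambda_0$ is transitive on its set of parabolic points
$F\cup\{\infty\}$. Its commensurator is generated by $\PGL_2(F)$ and by
complex conjugation, which normalizes $\Lambda_0$ (see~\cite{MR}). We identify
the translations fixing a parabolic point $p$ with $\mathbb C$ by moving $p$
to $\infty$ with an element of $\Lambda_0$. This is well-defined up to units
of $\OO$.

\smallskip\noindent{\em Step 1: the manifolds.}
Let $s=\left(\begin{smallmatrix}0&i\\i&0\end{smallmatrix}\right)$, which acts
as $z\mapsto1/z$. The matrices $s^j(1+\varpi^2Y)$, where $Y$ has zero
diagonal, form a subgroup of ${\rm SL}_2(\OO/\varpi^3)$. Let
$\Theta<\Lambda_0$ be the image of the group of matrices in
${\rm SL}_2(\OO)$ that lie in this subgroup modulo $\varpi^3$ and are trivial
modulo $3$.

By the last condition $\Theta$ is torsion-free and its cusp groups $\Theta_p$
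consist of translations. So it defines a piece $W$. The translation by $t$ is
$1+t\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ at $\infty$ and
$1+t\left(\begin{smallmatrix}-1&1\\-1&1\end{smallmatrix}\right)$ at $1$. Hence
$$\Theta_\infty=3\varpi^2\OO,\qquad\Theta_1=3\varpi^3\OO.$$
Reduction modulo $\varpi$ shows that $\infty,1,-1$ represent distinct cusps.

Let $N$ be the double of $W$. To build $M$, take two copies of $W$. In each
copy glue the torus of $\infty$ to the torus of $1$ by multiplication by
$\varpi$. Glue every other torus to its twin in the other copy by the
identity. Let $\Gamma=\pi_1(M)$.

Let $\Lambda$ be the double of $\Lambda_0$ along the stabilizer of $\infty$.
Its Bass--Serre tree $T'$ is a tree of lattices, with two orbits of vertices
and two orbits of oriented edges. The preimage of $\Theta$ under the
retraction $\Lambda\to\Lambda_0$ is $\pi_1(N)$. It has finite index, and its
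tree is $T'$.

\smallskip\noindent{\em Step 2: the equations.}
Let $\mathcal T$ be the Bruhat--Tits tree of $\PGL_2(F)$ at $\varpi$. It is
$6$-regular, and $\Lambda_0$ fixes a single vertex $o$. Each
$p\in F\cup\{\infty\}$ is an end of $\mathcal T$. Let $\beta_p$ be the
Busemann function that vanishes at $o$ and decreases towards $p$. The group
$\Theta$ acts on the ball of radius $2$ around $o$ through
$\langle s\rangle$. Some element acts there as $s$, because
${\rm SL}_2(\OO)\to{\rm SL}_2(\OO/3\varpi^3)$ is onto.

For $a\in\PGL_2(F)$, the translations of $a\Lambda_0a^{-1}$ at $p$ form a
fractional ideal $\mathfrak j_p(a)$, and
\begin{equation}\label{e ideal}
{\rm val}_\varpi\,\mathfrak j_p(a)=\beta_p(ao).
\end{equation}
Indeed we may assume that $p=\infty$ and $a(z)=\alpha z+\alpha'$, and then
$\mathfrak j_p(a)=\alpha\OO$. If $a\in\PGL_2(\OO[1/\varpi])$, this ideal is a
power of $\varpi\OO$. Moreover $a\mapsto ao$ identifies
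$\PGL_2(\OO[1/\varpi])/\Lambda_0$ with the vertex set of $\mathcal T$.

Identify each $(\HH_v,\Gamma_v)$ with $(\HH^3,\Theta)$ and each
$(\HH_w,\Lambda_w)$ with $(\HH^3,\Lambda_0)$. Let $\nu$ be a non-zero, finite,
$\Theta$-invariant measure on the vertices of $\mathcal T$. It defines a
weight: put $x_a=\nu(ao)$ for $a\in\PGL_2(\OO[1/\varpi])$, and $x_a=0$
otherwise.

The $\Lambda$-orbit of an $F$-linear edge germ $A$ with target $e$ is
determined by the orbit of its source and by the ideal $AL_f$. So
$x(A)=\nu\{\beta_{p_e}=k\}$ if $A$ is $F$-linear with $AL_f=\varpi^k\OO$, and
$x(A)=0$ for the other edge germs. The matching equations are therefore
automatic at the tori glued by the identity. At the two remaining tori they
read
$$\nu\{\beta_\infty=k\}=\nu\{\beta_1=k+1\}\qquad(k\in\Z).$$
Equivalently, they say that the following formal series vanishes:
$$\mathcal D(\nu)=\sum_y\nu(y)\big(t^{\beta_\infty(y)+1}-t^{\beta_1(y)}\big).$$

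\smallskip\noindent{\em Step 3: a summable solution.}
Root $\mathcal T$ at $o$. Let $y\neq o$ lie on the ray from $o$ to $p$, and
let $R_d$ be the mean of $t^{\beta_p-\beta_p(y)}$ over the descendants of $y$
at depth $d$. Then $R_0=1$ and $R_d=\frac45t^d+\frac15t^{-1}R_{d-1}$, so
\begin{equation}\label{e R}
25R_d-t^{-2}R_{d-2}=20t^d+4t^{d-2}\qquad(d\geq2).
\end{equation}
Consider the following $\Theta$-invariant measures.
\begin{itemize}
\item $\sigma_d$ has mass $2$, and is uniform on the vertices at distance
$d+1$ from $o$ in the directions of $0$ and $\infty$.
\item $\sigma'_d$, for $d\geq2$, has mass $1$, and is uniform on the vertices
at distance $d$ from $o$ that are reached by first taking two steps towards
$1$.
\item $\sigma''_d$ has mass $1$, and is uniform on the vertices at distance
$d$ from $o$ in the direction of $-1$. For $d=0$ it is concentrated at $o$.
\end{itemize}
From the definitions,
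\begin{align*}
\mathcal D(\sigma_d)&=t^{d+2}+R_d-2t^{d+1},\\
\mathcal D(\sigma'_d)&=t^{d+1}-t^{-2}R_{d-2},\\
\mathcal D(\sigma''_d)&=(t-1)t^d.
\end{align*}
Using~(\ref{e R}) we find
\begin{align*}
\mathcal D(25\sigma_d+\sigma'_d)&=25t^{d+2}-49t^{d+1}+20t^d+4t^{d-2}\\
&=(t-1)(25t^{d+1}-24t^d-4t^{d-1}-4t^{d-2}).
\end{align*}
So $\mathcal D$ vanishes on the signed measure
$$\nu_d=25\sigma_d+\sigma'_d
-25\sigma''_{d+1}+24\sigma''_d+4\sigma''_{d-1}+4\sigma''_{d-2}.$$
Let $r=9/10$ and $\nu=\sum_{d\geq2}r^d\nu_d$. The series converges in total
variation, so $\mathcal D(\nu)=0$. Negative terms occur only for $\sigma''_j$
with $j\geq3$, and the total coefficient of such a measure is
$$r^{j-1}(-25+24r+4r^2+4r^3)=2.756\,r^{j-1}>0.$$
Thus $\nu$ is a positive finite measure. By Proposition~\ref{p glue}, $\Gamma$
is measure equivalent to $\Lambda$, hence to $\pi_1(N)$.

\smallskip\noindent{\em Step 4: there is no virtual isomorphism.}
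Suppose there is one. The groups $\Gamma$ and $\pi_1(N)$ are torsion-free, so
they have isomorphic subgroups of finite index, and hence a countable
coupling. Proposition~\ref{p geo} gives a geometric isomorphism $g:T'\to T$
that conjugates a subgroup of finite index of $\Lambda$ onto a subgroup
$\Gamma'$ of finite index of $\Gamma$.

For $v=gw$ we can then write $g_w\Lambda_wg_w^{-1}=a_v\Lambda_0a_v^{-1}$ with
$a_v\in\PGL_2(F)$. Let $y_v=a_vo$ be the vertex fixed by this lattice. The
distance $d(o,y_v)$ depends only on $\Gamma'v$, so it attains a maximum $l$ at
some $v$.

The orbit $\Theta\cdot\infty$ has ends in two different directions from $o$.
So there is an edge $e$ at $v$ with $p_e\in\Theta\cdot\infty$ and
$\beta_{p_e}(y_v)=l$. Let $v'$ be its other endpoint. The ideals
$\mathfrak j_{p_e}(a_v)$ and $\mathfrak j_{p_{\bar e}}(a_{v'})$ describe the
same subgroup of $\Gamma_e\otimes\Q$, namely the image of $L_{g^{-1}e}$. By
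the choice of the gluing, the second is $\varpi$ times the first.
From~(\ref{e ideal}) we get $d(o,y_{v'})\geq\beta_{p_{\bar e}}(y_{v'})=l+1$, a
contradiction.
\end{proof}

\begin{rem}
The manifold $M$ just constructed is not orientable. Its orientation cover and
$N$ form an orientable example.
\end{rem}

\section{Corollaries}\label{s cor}

We start with two families to which Theorem~\ref{t rig} applies.

\begin{cor}
The group of a Whitehead double of any hyperbolic knot other than the
figure-eight knot is superrigid. For each $n\geq3$ there is a closed
aspherical $n$-manifold with superrigid fundamental group.
\end{cor}

\begin{proof}
The exterior of the Whitehead double has two pieces, the exterior of the
Whitehead link and that of the given knot. The second is non-arithmetic
by~\cite{Re}. In every dimension there are non-arithmetic cusped hyperbolic
manifolds~\cite{GPS}, and they have finite covers whose cusp sections are
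tori~\cite{MRS}. Take the double of the resulting piece.
\end{proof}

In the last two statements $M$ is any piecewise hyperbolic manifold, and all
actions are free, ergodic and probability-preserving. Following~\cite{K2}, we
say that a group acts {\em aperiodically} if its subgroups of finite index act
ergodically. In a mixing action of $\Gamma$ all the groups $\Gamma_e$ act
aperiodically.

\begin{cor}\label{c oe}
Let $\Gamma=\pi_1(M)$ act on $X$, with each $\Gamma_e$ acting aperiodically.
Let a countable group $\Lambda$ have an action on $Y$ that is stably orbit
equivalent to it. Then there is a finite normal subgroup $K<\Lambda$ such that
$\Gamma$ embeds with finite index in $\Lambda/K$, and the action of
$\Lambda/K$ on $Y/K$ is induced from $X$. If the two actions are orbit
equivalent, they are conjugate.
\end{cor}

\begin{proof}
By~\cite{Fu2} there is a coupling $\Sigma$ with $\Sigma/\Lambda\cong X$ and
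$\Sigma/\Gamma\cong Y$. Apply Proposition~\ref{p weight} and divide by
$K=\ker\rho$, so that $\Lambda<\GG$ and each $\Sigma_a$ injects into $X$.

Let $a,a'$ have adjacent sources, with $m(\Sigma_a\cap\Sigma_{a'})>0$. By
Step~3 of that proof, the intersection is invariant under $D_A$. Its image in
$X$ is thus invariant under a subgroup of finite index of $\Gamma_e$, so it is
all of $X$. Hence $\Sigma_a=\Sigma_{a'}$, and this set is a fundamental domain
for $\Lambda$.

Moving along the tree, we see that $\Psi$ is equal to a constant $g$ on
$\Sigma_a$. So $\Psi$ takes values in $g\Lambda$, and
$\gamma\mapsto g^{-1}\gamma g$ embeds $\Gamma$ in $\Lambda$. The graph of this
embedding is the stabilizer of $\Sigma_a\cong X$. Therefore the action on
$\Sigma/\Gamma$ is induced from $X$, and the index is finite. For the original
coupling, $m(\Sigma/\Gamma)/m(\Sigma/\Lambda)$ is $|K|$ times this index. For
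an orbit equivalence that ratio is $1$.
\end{proof}

\begin{cor}
Let $X$ be as in Corollary~\ref{c oe}. If
$L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$, then the two
actions are conjugate.
\end{cor}

\begin{proof}
The group $\Gamma$ is an amalgam or an HNN extension over $\Gamma_e$. This
subgroup has infinite index in the vertex groups, and it meets one of its
conjugates trivially. By~\cite{Io} and~\cite[Theorem 5.1]{Va}, $L^\infty(X)$
is then the only Cartan subalgebra of the crossed product up to unitary
conjugacy. So the actions are orbit equivalent, and Corollary~\ref{c oe}
applies.
\end{proof}

\end{document}
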